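\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\GL}{GL}
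\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Values of deformed Drinfeld quasi-modular forms]{Algebraic independence of values of deformed Drinfeld quasi-modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pellarin introduced deformations of Drinfeld quasi-modular forms which depend on a parameter $t$. We consider these series and their derivatives in $t$ at any number of algebraic parameters unrelated by Frobenius, together with the basic quasi-modular forms and the uniformizer at infinity. We show that at every point of the Drinfeld upper half-plane all but at most one of their values are algebraically independent, and that the same is true at each finite place. The main step is an optimal multiplicity estimate, which we prove with the theory of modular forms modulo a prime.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{BP1}, Bosser and Pellarin study Drinfeld quasi-modular forms with a view to an analogue of Nesterenko's theorem \cite{Ne}, and in \cite{Pe1} Pellarin places these forms in a family. Let $A=\F_q[\theta]$, $K=\F_q(\theta)$ and $K_\infty=\F_q(\!(1/\theta)\!)$, with $|\theta|=q$. Let $\C_\infty$ be a completed algebraic closure of $K_\infty$, and let $\Omega=\C_\infty\setminus K_\infty$. With $e_C$ the Carlitz exponential and $\tpi$ its period, put $u(z)=1/e_C(\tpi z)$ and $u_a(z)=u(az)$. The basic forms are
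\begin{equation}\label{eq:Egh}
E=\sum_a a\,u_a,\qquad g=1-(\theta^q-\theta)\sum_a u_a^{q-1},\qquad h=-\sum_a a^q u_a,
\end{equation}
and the deformations are
\begin{equation}\label{eq:EF}
\bE(z,t)=\sum_a a(t)\,u_a,\qquad \bF(z,t)=\sum_a a(t)\,u_a^q,
\end{equation}
where $a$ runs over the monic elements of $A$ (see \cite{Ge,Lo,Pe2} for these expansions).

It is conjectured in \cite{BP1} that for every $z\in\Omega$, three of the numbers $u(z)$, $E(z)$, $g(z)$, $h(z)$ are algebraically independent over $K$. Ably, Denis and Recher \cite{ADR} had earlier proved the analogue of the Mahler--Manin conjecture, which gives one transcendental number. The results of \cite{Pa,CP} give algebraic independence for Drinfeld modules defined over $\overline K$. Using \eqref{eq:EF}, Pellarin \cite{Pe1} and Bosser and Pellarin \cite{BP2} bounded the order at infinity of a quasi-modular form of given weight and depth, optimally up to a logarithm. These bounds do not cover polynomials which involve $u$.

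Here we determine what happens for the deformed series themselves. Any number of them can be adjoined to $u,E,g,h$, and the transcendence degree still falls short of the maximum by at most one. Put $\xi_0=\theta$, and let $\xi_1,\dots,\xi_m$ be algebraic over $K$. We assume that
\begin{equation}\label{eq:hyp}
\text{the elements $\xi_i^{q^k}$ \ ($0\le i\le m$, $k\ge0$) are pairwise distinct.}
\end{equation}
Let $\partial^j$ be the $j$th Hasse derivative in $t$. For $\ell\ge1$ we consider the $\kappa:=2m\ell+4$ functions
\begin{equation}\label{eq:list}
u,\quad E,\quad g,\quad h,\quad \partial^j\bE(\,\cdot\,,\xi_i),\quad \partial^j\bF(\,\cdot\,,\xi_i)\qquad(1\le i\le m,\ 0\le j<\ell),
\end{equation}
which we denote by $f_1=u,f_2,\dots,f_\kappa$.

\begin{theorem}\label{T:main}
Suppose that $\xi_1,\dots,\xi_m\in\C_\infty$ are algebraic over $K$ and satisfy \eqref{eq:hyp}. Then for every $z\in\Omega$, at least $\kappa-1$ of the numbers $f_1(z),\dots,f_\kappa(z)$ are algebraically independent over $K$.
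\end{theorem}

For $m=0$ this reduces to the statement conjectured in \cite{BP1}. The bound is sharp for all $m$ and $\ell$, since $u(z)$ can be algebraic. At such a point the theorem shows, for example, that the infinitely many numbers $\sum_a a(\theta^n)u(az)$ with $n\ge1$ and $q\nmid n$ are algebraically independent. A condition such as \eqref{eq:hyp} is needed, since $\bF(z,\xi^q)=\bE(z,\xi)^q$. In Theorem~\ref{T:finite} we obtain the same result at the finite places of $K$.

Both results depend on the following estimate, in which $\ord$ is the order of vanishing of the $u$-expansion. By linear algebra it is optimal apart from the constant.

\begin{theorem}\label{T:mult}
Assume \eqref{eq:hyp}, and let $L_0,L\ge1$. If $P\in\overline K[X_1,\dots,X_\kappa]$ is non-zero, of degree at most $L_0$ in $X_1$ and of total degree at most $L$ in the other variables, then
\[
\ord P(f_1,\dots,f_\kappa)\le c\,L_0L^{\kappa-1},
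\]
where $c$ depends only on $q$, $\ell$ and the $\xi_i$.
\end{theorem}

The deduction of Theorem~\ref{T:main} follows Nesterenko's plan \cite{Ne}. Pellarin \cite[\S1]{Pe1} identifies two obstacles to that plan: hyperderivatives do not readily give a multiplicity estimate, and the coefficients of the $u$-expansions grow exponentially. For the first, we reduce modulo a prime whose norm is comparable to $L$. The series $f_2,\dots,f_\kappa$ then become functions on a single modular curve, but they acquire no relation of degree $L$. For the second, we test $u$-expansions against a basis of digit polynomials like that of Carlitz \cite{Ca}.

\section{Background}

Implied constants may depend on $q$, $\ell$, the $\xi_i$ and the point of evaluation. We write $\F$ for the algebraic closure of $\F_q$, and $C_a$ for the Carlitz polynomial of $a\in A$, so that $C_\theta(X)=\theta X+X^q$. Since $u_a=1/C_a(1/u)\in u^{|a|}A[\![u]\!]$, the series \eqref{eq:list} have coefficients in
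\[
\cA:=\F_q[\theta,\xi_1,\dots,\xi_m].
\]
For $D\ge1$ let $\cA_D\subset\cA$ be the space of polynomials of degree at most $D$ in these generators. Its non-zero elements are functions with $O(D)$ poles on a fixed curve. So for any fixed place $v$ of that curve we have
\begin{equation}\label{eq:liou}
\dim_{\F_q}\cA_D\ll D,\qquad \bigl|\log|a|_v\bigr|\ll D\quad(0\ne a\in\cA_D).
\end{equation}

We refer to \cite{Ge} for the following facts. The forms $g=1+\cdots$ and $h=-u+\cdots$ have weights $q-1$ and $q+1$, and $h$ has no zero on $\Omega$. Every modular form for $\GL_2(A)$ is an isobaric polynomial in $g$ and $h$. We put $\Delta=-h^{q-1}$ and $J=g^{q+1}/\Delta$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(A)$ we have
\begin{equation}\label{eq:Etrans}
E(\gamma z)=\frac{(cz+d)^2}{\det\gamma}\left(E(z)-\frac{c}{\tpi(cz+d)}\right),
\end{equation}
and with $\Theta=u^2\,d/du$ we have
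\begin{equation}\label{eq:Theta}
\Theta g=-Eg-h,\qquad \Theta h=Eh.
\end{equation}

Let $|z|_{\rm i}$ be the distance from $z$ to $K_\infty$. After translating $z$ by an element of $A$, either $|z|=|z|_{\rm i}\ge1$ or $|z|_{\rm i}\le|z|<1$. The product $e_C(\tpi z)=\tpi z\prod_{a\ne0}(1-z/a)$ then shows that $|\tpi u(z)|$ is less than, equal to, or greater than $1$ according as $|z|_{\rm i}$ is greater than, equal to, or less than $1$. Thus $u$ identifies $\{|z|_{\rm i}\ge1\}/A$ with the punctured disc $0<|u|\le|\tpi|^{-1}$, where $|\tpi|=q^{q/(q-1)}$. The product also gives $|u(z)|\ll_w|z|_{\rm i}^{-w}$ for each $w\ge1$. Since $|\partial^ja(\xi)|\le\max(1,|\xi|)^{\deg a}$, the functions \eqref{eq:list} are holomorphic on $\Omega$. Moreover, setting
\[
\|f\|_k:=\sup\{|f(z)|:|z|_{\rm i}\ge q^{-k}\},
\]
we have
\begin{equation}\label{eq:growth}
\|f_i\|_k\le c^{k+1}\qquad(k\ge0),
\end{equation}
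where $c$ is uniform when $\xi_1,\dots,\xi_m$ range over a bounded subset of $\C_\infty$.

Let $\tau$ be the operator which fixes $t$ and raises the coefficient of each power of $t$ to the $q$th power. Let $e_z$ be the exponential of the lattice $\Lambda_z=\tpi(Az+A)$. Its Drinfeld module is given by $\phi_\theta=\theta+g\tau+\Delta\tau^2$. Define
\[
\bs=\sum_{i\ge0}e_z(\tpi\theta^{-i-1})t^i,\qquad \bs_C=\sum_{i\ge0}e_C(\tpi\theta^{-i-1})t^i,\qquad \bd=\bs/\bs_C.
\]
By \cite[\S2]{Pe1} we have $\tau\bs_C=(t-\theta)\bs_C$, $\bd\in1+uA[t][\![u]\!]$, and
\begin{equation}\label{eq:d}
\bd=g\,\tau\bd+(t-\theta^q)\Delta\,\tau^2\bd.
\end{equation}
Pellarin \cite{Pe2} proved that the series \eqref{eq:EF} are given by
\begin{equation}\label{eq:Ed}
\bE=-h\,\tau\bd,\qquad \bF=\tau\bE.
\end{equation}
It follows that
\begin{equation}\label{eq:Phi}
\begin{pmatrix}\bE\\ \bF\end{pmatrix}=\Phi\cdot\tau\begin{pmatrix}\bE\\ \bF\end{pmatrix},\qquad
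\Phi:=\begin{pmatrix}-g^q/\Delta&(t-\theta^{q^2})/\Delta\\1&0\end{pmatrix}.
\end{equation}

Let $\sigma$ be the substitution $z\mapsto\theta z$, that is, $u\mapsto u^q/(1+\theta u^{q-1})$.

\begin{lemma}\label{L:isog}
There exist $U,V\in A[\![u]\!]$ such that
\begin{gather}
g=U+\theta^qV,\qquad \sigma g=U+\theta V,\qquad \Delta=U^qV,\qquad \sigma\Delta=UV^q,\label{eq:UV}\\
t\,\sigma\bd=\theta\bd+(t-\theta)U\,\tau\bd.\label{eq:sigmad}
\end{gather}
\end{lemma}

\begin{proof}
Both inclusions in $\Lambda_{\theta z}\subset\Lambda_z\subset\theta^{-1}\Lambda_{\theta z}$ have index $q$. So there are $U(z)$ and $V(z)$ with
\[
e_z(x)=(1+V\tau)e_{\theta z}(x),\qquad e_{\theta z}(\theta x)=(\theta+U\tau)e_z(x).
\]
The Drinfeld modules at $z$ and $\theta z$ are therefore $(1+V\tau)(\theta+U\tau)$ and $(\theta+U\tau)(1+V\tau)$, which gives \eqref{eq:UV}. By \eqref{eq:Egh}, $V=(g-\sigma g)/(\theta^q-\theta)$ lies in $A[\![u]\!]$, and hence so does $U$. The second identity above gives $t\,\sigma\bs=(\theta+U\tau)\bs$, and we divide by $\bs_C$ to obtain \eqref{eq:sigmad}.
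\end{proof}

Define hyperderivatives $D_n$ by
\[
\cT f:=f\left(\frac{u}{1+u\,e_C(\eps)}\right)=\sum_{n\ge0}(D_nf)\,\eps^n.
\]
On $\Omega$ this is the Taylor expansion of $f(z+\eps/\tpi)$, and the $D_nf$ are holomorphic when $f$ is \cite{US}. Let $\cO$ be the ring of Laurent series generated over $\F_q$ by
\begin{equation}\label{eq:gens}
\theta,\ \xi_1,\dots,\xi_m,\ f_1,\dots,f_\kappa,\ h^{-1}.
\end{equation}
The \emph{size} of $f\in\cO$ is the least degree of a polynomial over $\F_q$ in these generators which represents it. The ring $K[E,g,h]$ is stable under the $D_n$ by \cite[Theorem 2]{BP1}. We need a quantitative statement which includes the deformations.

\begin{lemma}\label{L:taylor}
For $n\ge0$ put $n^*=(n+1)\log^2(n+2)$. There is a non-zero $\delta_n\in\cA_{O(n^*)}$ such that for every $f\in\cO$ of size $s$, the series $\delta_nD_nf$ lies in $\cO$ and has size $O(s+n^*)$.
\end{lemma}

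\begin{proof}
We have $e_C(\eps)=\sum\eps^{q^i}/d_i$, where $d_0=1$ and $d_i\in A$ has degree $iq^i$. Set
\[
\beta_n=\prod_{i\ge1}d_i^{\lfloor n/q^i\rfloor},\qquad
\delta_n=\beta_n\prod_{i\ge0}\prod_{l=1}^m\bigl(\xi_l-\theta^{q^{i+2}}\bigr)^{\ell\lfloor n/q^i\rfloor}.
\]
Then $\delta_n\ne0$ by \eqref{eq:hyp}. As formal polynomials in $\theta$ and the $\xi_l$, these have degree $O(n^*)$ and satisfy $\beta_a\beta_b\mid\beta_{a+b}$ and $\delta_a\delta_b\mid\delta_{a+b}$.

Call $\sum y_n\eps^n$ \emph{$\beta$-bounded} if there are $c,c'$ such that each $\beta_ny_n$ lies in $\cO$ and has size at most $\deg\beta_n+cn+c'$. Define \emph{$\delta$-bounded} similarly; it is a weaker condition. When bounded series with a common $c$ are multiplied, $c$ is unchanged and the constants $c'$ add. So it suffices to prove that $\cT f$ is $\delta$-bounded for each generator $f$. Note that the inverse of a $\beta$-bounded series with constant term $1$ is $\beta$-bounded. So is the derivative in $\eps$ of a $\beta$-bounded series, since $\beta_{n+1}=\beta_n$ unless $q\mid n+1$. In particular $\cT u$ is $\beta$-bounded.

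Let $f$ be $g$ or $h$, of weight $w$, and define $f^{[n]}$ by
\begin{equation}\label{eq:fn}
(1-E\eps)^{-w}f(z_\eps)=\sum_{n\ge0}f^{[n]}\eps^n,\qquad z_\eps:=z+\frac{\eps}{\tpi(1-E\eps)}.
\end{equation}
If $\eps'=\eps\det\gamma/(cz+d)^2$, then \eqref{eq:Etrans} gives $(\gamma z)_{\eps'}=\gamma z_\eps$ and
\[
cz_\eps+d=(cz+d)\,\frac{1-E(\gamma z)\eps'}{1-E(z)\eps}.
\]
Hence $f^{[n]}$ is modular of weight $w+2n$, say $f^{[n]}=\sum_bc_b\,g^{a(b)}h^b$. Since $\beta_nD_n$ preserves $A[\![u]\!]$, we have $\beta_nf^{[n]}\in A[\![u]\!]$, and so $\beta_nc_b\in A$. Fix $r<1$ so small that $g-1$, $1+h/u$ and $E$ have Gauss norm less than $1$ on $|u|=r$. The $D_n$ do not increase this norm, so $f^{[n]}$ has norm at most $1$. Its norm equals $\max|c_b|r^b$, and therefore $\deg c_b\le O(n+1)$. Inverting \eqref{eq:fn}, we see that
\[
\cT f=\sum_{n\ge0}f^{[n]}\eps^n(1+E\eps)^{-w-n}
\]
is $\beta$-bounded. Then so are $\cT h^{-1}$ and, by \eqref{eq:Theta}, $\cT E=-(\cT h)^{-1}\frac{d}{d\eps}\cT h$.

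Finally, suppose that $q^{k-1}\le n<q^k$, and put $\Phi_k=\Phi\cdot\tau\Phi\cdots\tau^{k-1}\Phi$. A series in $u^{q^k}$ is fixed by $\cT$ modulo $\eps^{q^k}$. So iterating \eqref{eq:Phi} gives
\[
D_n\begin{pmatrix}\bE\\ \bF\end{pmatrix}=(D_n\Phi_k)\,\Phi_k^{-1}\begin{pmatrix}\bE\\ \bF\end{pmatrix}.
\]
Let $\pi_k(t)=\prod_{i<k}(t-\theta^{q^{i+2}})$. The entries of $\Phi_k$ and of $\pi_k\Phi_k^{-1}$ are polynomials of degree $O(n)$ in $t,\theta,g,h^{\pm1}$. By the previous paragraph, those of $\beta_nD_n\Phi_k$ have degree at most $\deg\beta_n+O(n)$ in $t$ and the generators. We now apply $\partial^j$ with $j<\ell$ and put $t=\xi_l$. The resulting denominator $\beta_n\pi_k(\xi_l)^\ell$ divides $\delta_n$, so the remaining generators have $\delta$-bounded expansions.
\end{proof}

We close with two known facts about reduction. Let $\fp\subset A$ be a prime of degree $d$, and embed $A/\fp$ in $\F$. Give $X$ and $Y$ the weights $q-1$ and $q+1$, and define isobaric polynomials $H_k$ of weight $q^k-1$ by $H_0=1$, $H_1=X$ and
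\begin{equation}\label{eq:H}
H_k=X^{q^{k-1}}H_{k-1}+(\theta^{q^{k-1}}-\theta)Y^{(q-1)q^{k-2}}H_{k-2}.
\end{equation}
\begin{itemize}
\item[(G)] The kernel of the map $\F[X,Y]\to\F[\![u]\!]$ which sends $X,Y$ to the reductions of $g,h$ is generated by $H_d-1$.
\item[(D)] Let $\phi$ be a Drinfeld module of rank two and characteristic $\fp$ over the rational function field $\F(J)$, with invariant $J$, and let $\fn$ be prime to $\fp$. Then the image of the Galois action on $\phi[\fn]$, taken modulo $\F_q^\times$, contains the image of $\SL_2(A/\fn)$.
\end{itemize}
The first is Gekeler's analogue \cite[(6.9) and Theorem 12.1]{Ge} of a theorem of Swinnerton-Dyer \cite{SD}. The second says that $\SL_2(A/\fn)$ preserves each geometric component of the modular curve of level $\fn$ in characteristic $\fp$. It follows from Drinfeld's smooth compactification of this curve over $A[1/\fn]$ \cite{Dr} and Zariski's connectedness theorem; see also \cite{BB}.

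\section{Proof of Theorem~\ref{T:mult}}

Let $Q=q^d\ge q^2+q$, and suppose that $\zeta_0,\dots,\zeta_m\in\F_Q$ are such that
\begin{equation}\label{eq:zeta}
\text{the elements $\zeta_i^{q^k}$ \ ($0\le i\le m$, $0\le k<d$) are pairwise distinct.}
\end{equation}
Until the final proof in this section we replace $\theta$ by $\zeta_0$ and $\xi_i$ by $\zeta_i$ in all series, without changing the notation. Put $\cF=\F(g,h)\subset\F(\!(u)\!)$. By (G) this is the function field of a plane curve of degree less than $Q$.

The first result accounts for the variable $u$. As in Mahler's method, we eliminate $u$ between a polynomial and its transform under a functional equation.

\begin{proposition}\label{P:u}
Let $\cF\subset\cL\subset\cL'\subset\F(\!(u)\!)$ be finite extensions with $\sigma\cL\subset\cL'$ and
\begin{equation}\label{eq:equal}
[\cL':\cL]=[\cL':\sigma\cL]=n.
\end{equation}
Let $G\in\cL[X]$ be non-zero, and suppose that the poles of its coefficients are bounded by an effective divisor of $\cL$ of degree $B$. Then
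\[
\ord G(u)\le B+\bigl(1+(q+1)nB\bigr)\deg G.
\]
\end{proposition}

\begin{proof}
Since $\ord h=1$, $\ord$ is a normalized valuation on both $\cL$ and $\cL'$. For a valuation $w$, let $w(G)$ be the least valuation of a coefficient of $G$. Put
\[
\hgt G=-\sum_ww(G),\qquad \nu(G)=\ord G(u)-\ord(G),
\]
where $w$ runs over the places of $\cL$. Both are non-negative and additive on products. We have $\hgt G\le B$ and $\ord(G)\le B$. So it suffices to show, for irreducible $G$ of degree $s\ge1$, that
\begin{equation}\label{eq:nu}
\nu(G)\le s\bigl(1+(q+1)n\hgt G\bigr).
\end{equation}
If $\hgt G=0$, then $G$ is proportional to $X-c$ with $c\in\F$, and $\nu(G)\le1$. Suppose that $\hgt G>0$, and scale $G$ so that $\ord(G)=0$. Let $G^\sigma$ be obtained by applying $\sigma$ to the coefficients, and put
\[
G^*(X)=(1+\theta X^{q-1})^s\,G^\sigma\left(\frac{X^q}{1+\theta X^{q-1}}\right).
\]
Then $G^*$ has degree $qs$, and $\ord G^*(u)=\ord\sigma(G(u))=q\,\nu(G)$.

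Suppose that $G$ and $G^*$ have a common root $\alpha$ in a finite extension $\cM$ of $\cL'$. Then $\alpha$ is non-constant, and $\alpha'=\alpha^q/(1+\theta\alpha^{q-1})$ is a root of $G^\sigma$, which is irreducible over $\sigma\cL$. The degrees of $\alpha$ and $\alpha'$ as functions in $\cM$ are
\[
[\cM:\cL]\,\frac{\hgt G}{s}\qquad\text{and}\qquad[\cM:\sigma\cL]\,\frac{\hgt G}{s}.
\]
These are equal by \eqref{eq:equal}. This is absurd, since the degree of $\alpha'$ is $q$ times that of $\alpha$.

So the resultant $\rho\in\cL'$ of $G$ and $G^*$ is non-zero. It is a combination of $G(u)$ and $G^*(u)$ with coefficients in $\F[\![u]\!]$, so $\ord\rho\ge\nu(G)$. At each other place of $\cL'$ we have $w(\rho)\ge qs\,w(G)+s\,w(G^\sigma)$. Over $\cL'$ both $G$ and $G^\sigma$ have height $n\hgt G$. The product formula therefore gives $\ord\rho\le(q+1)sn\hgt G$, and \eqref{eq:nu} follows.
\end{proof}

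Two lemmas will let us apply the proposition. The congruence for $E$ in the first is due to Vincent \cite{Vi}.

\begin{lemma}\label{L:weights}
The series $E$ is a polynomial over $\F$ of degree less than $Q$ in $g$ and $h$. If $(q+1)L<Q-1$, then $E,g,h$ satisfy no non-zero polynomial over $\F$ of degree at most $L$.
\end{lemma}

\begin{proof}
Write $H_k'=\partial H_k/\partial X$. Applying $\Theta$ to $H_d(g,h)=1$ and using \eqref{eq:Theta}, we get $E=-hH_d'(g,h)$. By (G), the ideal of relations among $E,g,h$ in $\F[W,X,Y]$ is therefore $(H_d-1,\ W+YH_d')$. If $W$ has weight $2$, this ideal is graded by the weight modulo $Q-1$. So a relation of degree at most $L$ would give a non-zero isobaric relation $P$ of weight less than $Q-1$.

Put $l=\deg_WP$. The polynomial $H_d^{\,l}P(-YH_d'/H_d,X,Y)$ is isobaric and divisible by $H_d-1$, so it is zero. From \eqref{eq:H} we find by induction that $H_{d-1}H_d'-H_dH_{d-1}'$ is a power of $Y$ times $\pm\prod_{0<k<d}(\theta^{q^k}-\theta)$, and this constant is not zero. Since $Y\nmid H_d$, the polynomials $H_d$ and $YH_d'$ are coprime. Hence $H_dW+YH_d'$ divides $P$. This is impossible, because it has weight $Q+1$.
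\end{proof}

\begin{lemma}\label{L:level}
There is a finite extension $\cL\subset\F(\!(u)\!)$ of $\cF$ which contains $f_2,\dots,f_\kappa$ and has the following properties.
\begin{enumerate}
\item The series $f_5,\dots,f_\kappa$ satisfy no non-zero polynomial over $\cF$ of degree less than $Q-1$.
\item The poles of $f_2,\dots,f_\kappa$ are bounded by an effective divisor of $\cL$ of degree at most $(q+1)Q^{\kappa-2}$.
\item There is a field $\cL'$ as in Proposition~\ref{P:u} with $n\le q^2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fp,\fq_1,\dots,\fq_m$ be the minimal polynomials of $\zeta_0,\dots,\zeta_m$. By \eqref{eq:zeta} they are distinct primes of degree $d$. Put $\fn=(\fq_1\cdots\fq_m)^\ell$, and consider $\phi_\theta=\theta+g\tau+\Delta\tau^2$ over $\cF$. By \eqref{eq:H}, $H_d(g,h)$ is $g^{(Q-1)/(q-1)}$ times a polynomial in $1/J$. So $g^{Q-1}$ and $h^{Q-1}$ lie in $\F(J)$, and $\cF/\F(J)$ is abelian. The module $\phi$ is a twist of one over $\F(J)$ by a character with values in $\F_q^\times$, and $\SL_2(A/\fn)$ is perfect because $Q>3$. Taking commutators in (D), we find that
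\begin{equation}\label{eq:mono}
\text{the Galois group of $\cF(\phi[\fn])/\cF$ contains $\SL_2(A/\fn)$.}
\end{equation}

Let $\cM$ be an algebraic closure of $\F(\!(u)\!)$. We work in $\cM[t]/(\fn(t))=\cM\otimes_{\F_q}A/\fn$, on which $\tau$ acts through the first factor. Let
\[
S=\{x\in\cM[t]/(\fn(t)):\phi_\theta(x)=tx\}.
\]
The coefficients of an element of $S$ lie in $\phi[\fn]$. The $\F_q$-dual $(A/\fn)^*$ is isomorphic to $A/\fn$, so we have a Galois-equivariant isomorphism
\[
S=\operatorname{Hom}_A\bigl((A/\fn)^*,\phi[\fn]\bigr)\cong\phi[\fn].
\]
In particular $S$ is free of rank two over $\F_q[t]/(\fn)$. By Lang's theorem there is a unit $\omega\in\F[t]/(\fn)$ with $\tau\omega=(t-\theta)\omega$. Then $x:=\omega\bd$ lies in $S$ by \eqref{eq:d}. Let $\cL$ be generated over $\cF$ by the coefficients of $x$. We have
\begin{equation}\label{eq:degL}
[\cL:\cF]\le\#S=Q^{2m\ell}=Q^{\kappa-4},
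\end{equation}
and $\cL$ contains $f_2,\dots,f_\kappa$ by \eqref{eq:Ed} and Lemma~\ref{L:weights}.

Since $\bd\equiv1\pmod u$, the element $x$ is a unit. So its annihilator is zero, and it belongs to a basis $x,x'$ of $S$. We claim that $y=x\,\tau x'-x'\,\tau x$ is also a unit. We have $\Delta\,\tau y=-(t-\theta)y$, so if $y$ vanishes at one root of $\fq_i$ then it vanishes at all of them. In that case $x'/x$ is fixed by $\tau$ modulo $\fq_i$, so $x'\equiv ax\pmod{\fq_i}$ for some $a\in\F_q[t]$. Then $(\fn/\fq_i)(x'-ax)=0$, which is impossible for a basis. This proves the claim.

By \eqref{eq:Ed} we have $\bE=-h\,\tau(x/\omega)$ and $\bF=\tau\bE$. Define $\bE'$ and $\bF'$ in the same way from $x'$. By the claim, $\bE\bF'-\bE'\bF$ is a unit. By \eqref{eq:mono}, the conjugates of $(\bE,\bF)$ over $\cF$ include
\[
a\,(\bE,\bF)+b\,(\bE',\bF')
\]
for every unimodular pair $(a,b)$ over $\F_q[t]/(\fn)$. The map $a\mapsto(\partial^ja(\zeta_i))_{i,j}$ is a bijection from $\F_q[t]/(\fn)$ to $\F_Q^{m\ell}$. Hence the conjugates of $(f_5,\dots,f_\kappa)$ include the image of $(\F_Q^\times)^{2m\ell}$ under an invertible linear map over $\cM$. No non-zero polynomial of degree less than $Q-1$ vanishes on such a set. This proves (1).

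For (2), let $\mathcal D=(g)_\infty+(h)_\infty+(q-1)(h)_0$. As a divisor of $\cF$ it has degree at most $(q+1)Q$. Suppose that at some place $w$ of $\cL$ we have
\[
|\lambda|_w>\max\bigl(1,\ |1/\Delta|_w,\ |g/\Delta|_w\bigr).
\]
Then $|\phi_\theta(\lambda)|_w=|\Delta\lambda^{q^2}|_w>|\lambda|_w$, and by iteration $\lambda$ is not a torsion point. So the poles of the coefficients of $x$, and hence of $\bd$, are bounded by $\mathcal D$. By \eqref{eq:Ed}, Lemma~\ref{L:weights} and the inequality $q^2+q\le Q$, the poles of $f_2,\dots,f_\kappa$ are bounded by $Q\mathcal D$. Now (2) follows from \eqref{eq:degL}.

For (3), let $\cL'=\cL(U,V,\sigma h)$. Since $d\ge2$, we have $\theta\ne0$, and $t$ is a unit modulo $\fn$. By \eqref{eq:UV} we have $\theta^qV=g-U$, $U^q(g-U)=\theta^q\Delta$ and $(\sigma h)^{q-1}=-UV^q$. So $[\cL':\cL]\le q^2-1$. Lemma~\ref{L:isog} gives $\sigma\cL\subset\cL'$. With $T=U/V$ we have
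\[
J=(T+\theta^q)^{q+1}/T^q,\qquad \sigma J=(T+\theta)^{q+1}/T.
\]
Both have degree $q+1$ in $T$, so $[\cL':\F(J)]=[\cL':\F(\sigma J)]$. Since $[\cL:\F(J)]=[\sigma\cL:\F(\sigma J)]$, we obtain \eqref{eq:equal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mult}]
We return to the original series. Let $\F_{q^{d_0}}$ be the constant field of the fraction field of $\cA$, and let $d$ be a large multiple of $d_0$. By Weil's theorem the corresponding curve has at least $Q/2$ points over $\F_Q$. We discard the poles of the $\xi_i$, and the zeros of the functions
\[
\xi_i^{q^k}-\xi_l\qquad\bigl(0\le i,l\le m,\quad 0\le k\le d/2,\quad (i,k)\ne(l,0)\bigr).
\]
These functions are non-zero by \eqref{eq:hyp}, so we discard only $O(\sqrt Q)$ points. Let $\zeta_i$ be the value of $\xi_i$ at a remaining point. A relation $\zeta_i^{q^k}=\zeta_l$ with $d/2<k<d$ would give $\zeta_l^{q^{d-k}}=\zeta_i$. So \eqref{eq:zeta} holds, and we may arrange that $(q+1)L+1<Q\ll L$.

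Let $\overline P$ be a non-zero polynomial over $\F$ with the degrees allowed in the theorem, and use the reduced series to form
\[
G(X)=\overline P(X,f_2,\dots,f_\kappa)\in\cL[X].
\]
Then $G\ne0$ by Lemma~\ref{L:weights} and Lemma~\ref{L:level}(1). By the rest of Lemma~\ref{L:level}, Proposition~\ref{P:u} applies with $B\le(q+1)LQ^{\kappa-2}$. It gives $\ord G(u)\le cL_0L^{\kappa-1}$.

Now form the matrix over $\cA$ whose rows list the coefficients, up to this order, of the allowed monomials in $f_1,\dots,f_\kappa$. We have shown that its rows are independent after reduction. So it has a non-zero maximal minor, and its rows are independent over $\overline K$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

Let $L$ be a large integer. We first construct an auxiliary function.

\begin{proposition}\label{P:aux}
There is a polynomial $\psi$ of degree $O(L)$ in $f_1,\dots,f_\kappa$, whose coefficients are elements of $A$ of degree $O(L\log L)$, such that
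\[
\psi=a_Mu^M+a_{M+1}u^{M+1}+\cdots,\qquad M\asymp L^\kappa,\qquad 0\ne a_M\in\cA_{O(L\log L)}.
\]
\end{proposition}

\begin{proof}
For $i=\sum i_jq^j$ with $0\le i_j<q$, put $G_i(X)=\prod_jC_{\theta^j}(X)^{i_j}$. This is monic of degree $i$. For $f=\sum_{n\ge1}a_nu^n$, let $b_i(f)$ be the coefficient of $u^1$ in $G_i(1/u)f$. It is the sum of $a_{i+1}$ and an $A$-linear combination of $a_1,\dots,a_i$. We claim that if $f$ is holomorphic on $\Omega$, then
\begin{equation}\label{eq:bi}
|b_i(f)|\le|\tpi|^{qk}\|f\|_k\qquad(k\ge1,\ i<q^k).
\end{equation}

For an $A$-periodic function $\varphi$, put $\operatorname{Tr}\varphi(y)=\sum_{\deg b<k}\varphi((y+b)/\theta^k)$. With $X=1/u(y/\theta^k)$ we have
\[
\sum_{C_{\theta^k}(\lambda)=0}\frac1{X+\lambda-Z}=\frac{\theta^k}{C_{\theta^k}(X-Z)}=\frac{\theta^ku(y)}{1-u(y)C_{\theta^k}(Z)}.
\]
Comparing powers of $Z$, we see that $\operatorname{Tr}u=\theta^ku$ and that $u^2\mid\operatorname{Tr}u^n$ for $n\ge2$. For $n\le0$, $\operatorname{Tr}u^n$ is a polynomial in $1/u$. So the coefficient of $u^1$ in $\operatorname{Tr}(G_i(1/u)f)$ is $\theta^kb_i(f)$. If $|z|_{\rm i}=q^{-k}$, then $|C_{\theta^j}(1/u(z))|=|1/u(\theta^jz)|\le|\tpi|$ for $j<k$, and so $|G_i(1/u(z))|\le|\tpi|^{(q-1)k}$. Cauchy's inequality on $|u(y)|=|\tpi|^{-1}$ now gives \eqref{eq:bi}.

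Let $\mu$ be one of the $L^\kappa$ monomials $u\,f_1^{n_1}\cdots f_\kappa^{n_\kappa}$ with $0\le n_l<L$. Replace $\xi_1,\dots,\xi_m$ for the moment by variables $t_1,\dots,t_m$. Then $b_i(\mu)$ lies in $\F_q[\theta,t_1,\dots,t_m]$. Its total degree is the logarithm to base $q$ of its maximum on the polydisc $|t_l|\le q$. By \eqref{eq:growth} and \eqref{eq:bi} this is $O(L\log(i+2))$. Specializing, we obtain
\begin{equation}\label{eq:bsize}
b_i(\mu)\in\cA_{O(L\log(i+2))}.
\end{equation}

Take $\psi=\sum c_\mu\mu$, where $c_\mu\in A$ has degree less than $H=\lceil L\log L\rceil$. There are $HL^\kappa$ unknowns over $\F_q$. By \eqref{eq:bsize} and \eqref{eq:liou}, each condition $b_i(\psi)=0$ with $i<L^\kappa$ amounts to $O(H)$ linear equations. So there is a non-trivial choice for which $M:=\ord\psi\gg L^\kappa$. Theorem~\ref{T:mult} gives $M\ll L^\kappa$. Finally $a_M=b_{M-1}(\psi)$, and we apply \eqref{eq:bsize} once more.
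\end{proof}

Two further lemmas are needed. The first bounds a derivative of $\psi$ from both sides.

\begin{lemma}\label{L:value}
Let $z_0\in\Omega$. There is an $n\ll L\log L$ such that $-\log|D_n\psi(z_0)|\asymp L^\kappa$.
\end{lemma}

\begin{proof}
By \eqref{eq:growth} and \eqref{eq:liou} we have
\begin{equation}\label{eq:psibounds}
\log\|\psi\|_k\le O(L\log L+Lk),\qquad \bigl|\log|a_M|\bigr|\ll L\log L.
\end{equation}
Consider the $q^k$ functions $\psi((y+b)/\theta^k)$ with $\deg b<k$. When $|y|_{\rm i}$ is large, each has absolute value $|a_M||u(y)|^{M/q^k}$. So their $i$th elementary symmetric function is a power series in $u(y)$ of order at least $iM/q^k$, bounded by $\|\psi\|_k^i$ on $|u|\le|\tpi|^{-1}$. Applying the Schwarz lemma to each of these, we find that
\begin{equation}\label{eq:schwarz}
|\psi(z)|\le\|\psi\|_k\,|\tpi u(\theta^kz)|^{M/q^k}\qquad(|z|_{\rm i}\ge q^{-k}).
\end{equation}
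The product $N_k$ of the $q^k$ functions satisfies
\begin{equation}\label{eq:norm}
|N_k(u)|=|a_M|^{q^k}|u|^M\prod_{z}\left|1-\frac{u}{u(\theta^kz)}\right|\qquad(|u|\le|\tpi|^{-1}),
\end{equation}
where $z$ runs with multiplicity over the zeros of $\psi$ in $\{|z|_{\rm i}\ge q^{-k}\}/A$.

Fix $k_0\ge0$ with $|\theta^{k_0}z_0|_{\rm i}>1$, and let $n_0$ be the number of these zeros for $k=k_0$. We have $|C_\theta(X)|=|X|^q$ for $|X|\ge|\tpi|$. So for $k\ge k_0$, each of these $n_0$ zeros satisfies $|u(\theta^kz)|\le|\tpi|^{-q^{k-k_0}}$. Taking the maximum of \eqref{eq:norm} on $|u|=|\tpi|^{-1}$ gives
\[
q^k\log|a_M|-M\log|\tpi|+n_0(q^{k-k_0}-1)\log|\tpi|\le q^k\log\|\psi\|_k.
\]
We choose the least $k$ with $q^k\ge M$, and deduce from \eqref{eq:psibounds} that $n_0\ll L\log L$.

Now fix a disc $\mathcal B=\{z_0+\eps/\tpi:|\eps|\le r\}$ with $r<1$ in the value group, so small that $|z|_{\rm i}$ and $|u(\theta^{k_0}z)|$ are constant on it. By \eqref{eq:schwarz} with $k=k_0$, we have $-\log\max_{\mathcal B}|\psi|\gg L^\kappa$. The image of $\mathcal B$ under $z\mapsto u(\theta^{k_0}z)$ contains a closed disc of some fixed radius $r'$ in the value group. Since the residue field is infinite, this disc has a point $u_1$ at distance at least $r'$ from every zero of $N_{k_0}$. Then \eqref{eq:norm} gives $-\log|N_{k_0}(u_1)|\ll L^\kappa$. Each factor of $N_{k_0}(u_1)$ is at most $\|\psi\|_{k_0}$, and one of them is a value of $\psi$ on $\mathcal B$. Hence
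\[
-\log\max_{\mathcal B}|\psi|\asymp L^\kappa.
\]
If $n\le n_0$ is the number of zeros of $\psi$ on $\mathcal B$, then $\max_{\mathcal B}|\psi|=|D_n\psi(z_0)|\,r^n$. The lemma follows.
\end{proof}

The second lemma is a case of Philippon's criterion \cite{Ph1,Ph2}. We include his argument, which is short when the coefficients are constants. For a place $v$ of $K$, let $\C_v$ be a completed algebraic closure of $K_v$.

\begin{lemma}\label{L:crit}
Let $x\in\C_v^n$. Suppose that for each large integer $L$ there is a polynomial $P_L$ over $\F$ with
\[
\deg P_L\ll L\log^3L,\qquad -\log|P_L(x)|_v\asymp L^\kappa.
\]
Then $\F(x)$ has transcendence degree at least $\kappa$ over $\F$.
\end{lemma}

\begin{proof}
We drop $v$ from the notation. We represent points of $\mathbb P^n(\C_v)$ by vectors of maximum norm $1$, and regard $x$ as such a point. The hypotheses persist when the $P_L$ are homogenized. Suppose that they hold for $L\ge L_1$. Then there is an $\eta\in(0,1]$ with
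\[
0<|P_L(x)|\le|P_{L+1}(x)|^\eta<1\qquad(L\ge L_1).
\]
Let $\mathcal H$ be the unit ball in the space of linear forms, and let $\mathcal H_x\subset\mathcal H$ consist of the forms which vanish at $x$. The maximum of a polynomial on a product of such balls is a Gauss norm, so it is multiplicative. Put $\dist(x,y)=\max_{l\in\mathcal H_x}|l(y)|$. For any form $P$ over $\F$ we have
\begin{equation}\label{eq:lip}
|P(y)|\le\max\bigl(|P(x)|,\dist(x,y)\bigr),\qquad |P(x)|\le\max\bigl(|P(y)|,\dist(x,y)\bigr).
\end{equation}

Let $Z\subset\mathbb P^n$ be an irreducible variety over $\F$ of dimension $s$, with Chow form $\Ch_Z$. We recall two classical properties (see \cite[Chapter X]{HP} or \cite[Chapter 5]{NP}). First, for fixed $l_1,\dots,l_s$ we have
\begin{equation}\label{eq:chow}
\Ch_Z(l_0,\dots,l_s)=c\prod_{i=1}^{\deg Z}l_0(y_i)\qquad\text{with }c\in\C_v,\ y_i\in Z(\C_v),
\end{equation}
and similarly in each of the other arguments. Second, suppose that $s\ge1$ and that a form $P$ over $\F$ of positive degree does not vanish on $Z$. Let $\sum n_jZ_j'$ be the intersection cycle, which has degree $\deg P\deg Z$. Then, up to a fixed factor in $\F^\times$,
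\[
\prod_j\Ch_{Z_j'}(l_1,\dots,l_s)^{n_j}=c^{\deg P}\prod_iP(y_i).
\]

Define $|Z|$ to be the maximum of $|\Ch_Z|$ on $\mathcal H_x^{s+1}$. The maximum on $\mathcal H^{s+1}$ is $1$. Passing from $\mathcal H$ to $\mathcal H_x$ one argument at a time in \eqref{eq:chow}, we obtain
\begin{equation}\label{eq:dist}
|Z|\ge\dist(x,Z)^{(s+1)\deg Z}.
\end{equation}
For $l_1,\dots,l_s\in\mathcal H_x$ we have $|c|\le1$ and $|c|\prod\dist(x,y_i)\le|Z|$. With \eqref{eq:lip}, this gives
\begin{equation}\label{eq:cut}
\prod_j|Z_j'|^{n_j}\le
\begin{cases}
\max(|Z|,|P(x)|)&\text{in all cases},\\
|Z|^\eta&\text{if }|P(x)|\le\dist(x,Z)^\eta.
\end{cases}
\end{equation}

Suppose that the transcendence degree is $r<\kappa$. Let $L$ be large, and let $N\asymp L\log^3L$ bound the degrees of $P_{L_1},\dots,P_L$. We construct irreducible varieties $Z_i$ of dimension $r-i$, for $0\le i\le r$, such that
\begin{equation}\label{eq:ind}
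\deg Z_i\ll N^i,\qquad -\log|Z_i|\gg L^\kappa N^{-i}\deg Z_i.
\end{equation}
We take $Z_0$ to be the Zariski closure of $x$ over $\F$, so that $|Z_0|=0$. Given $Z_i$, we see from \eqref{eq:dist} and \eqref{eq:ind} that $\dist(x,Z_i)\to0$ as $L\to\infty$, because $L^\kappa/N^r\to\infty$. So by \eqref{eq:lip}, $P_{L_1}$ does not vanish on $Z_i$.

If $i<r$, let $L'\le L$ be the largest index for which $P_{L'}$ does not vanish on $Z_i$, and intersect $Z_i$ with $P_{L'}=0$. If $L'=L$ we use the first case of \eqref{eq:cut}. If $L'<L$, then $|P_{L'+1}(x)|\le\dist(x,Z_i)$ by \eqref{eq:lip}, and we use the second. Either way,
\[
-\sum_jn_j\log|Z_j'|\gg L^\kappa N^{-i}\deg Z_i,\qquad \sum_jn_j\deg Z_j'\le N\deg Z_i.
\]
So some $Z_j'$ can serve as $Z_{i+1}$.

At the last step $Z_r$ is a point $y\in\mathbb P^n(\F)$ with $P_{L_1}(y)\ne0$, and so $|P_{L_1}(y)|=1$. This contradicts \eqref{eq:lip}.
\end{proof}

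\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $x$ be the vector of values of the generators \eqref{eq:gens} at the given point $z_0$, and take $n$ as in Lemma~\ref{L:value}. By Lemma~\ref{L:taylor}, $\delta_nD_n\psi$ is a polynomial $P_L$ over $\F_q$ of degree $O(L\log^3L)$ in these generators. This identity of $u$-expansions holds on all of $\Omega$, which is connected. By \eqref{eq:liou} and Lemma~\ref{L:value} we have $-\log|P_L(x)|\asymp L^\kappa$. Lemma~\ref{L:crit} shows that $\F(x)$ has transcendence degree at least $\kappa$ over $\F$, and hence at least $\kappa-1$ over $K$. Since the $\xi_i$ are algebraic over $K$, the theorem follows.
\end{proof}

\section{The finite places}

Let $v$ be a finite place of $K$. The coefficient of $u^n$ in $\bE$ or $\bF$ lies in $A[t]$ and has degree at most $\log_qn$ in $t$. So for any $\xi_1,\dots,\xi_m\in\C_v$, the series \eqref{eq:list} converge on the disc $|u|_v<1$.

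\begin{theorem}\label{T:finite}
Suppose that $\xi_1,\dots,\xi_m\in\C_v$ are algebraic over $K$ and satisfy \eqref{eq:hyp}. Then for every $u_0\in\C_v$ with $0<|u_0|_v<1$, at least $\kappa-1$ of the values of $f_1,\dots,f_\kappa$ at $u=u_0$ are algebraically independent over $K$.
\end{theorem}

Theorem~\ref{T:mult}, Lemma~\ref{L:taylor} and Proposition~\ref{P:aux} are statements about formal series over $\cA$, so only Lemma~\ref{L:value} has to be replaced.

\begin{lemma}\label{L:valuev}
There is an $n\ll L\log L$ such that $-\log|D_n\psi(u_0)|_v\asymp L^\kappa$.
\end{lemma}

\begin{proof}
The coefficients of $\psi$ satisfy $|a_i|_v\le i^{O(L)}$, and $|\log|a_M|_v|\ll L\log L$ by \eqref{eq:liou}. Put $\rho=|u_0|_v$, and let $M+n_0$ be the largest index at which $|a_i|_v\rho^i$ is maximal. Then
\[
|a_M|_v\le(M+n_0)^{O(L)}\rho^{n_0},
\]
so that $n_0\ll L\log L$. On the disc $|u|_v\le\rho$ we have $|\psi(u)|_v\le\rho^M\exp(O(L\log L))$ and
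\[
|\psi(u)|_v=|a_Mu^M|_v\prod_{j=1}^{n_0}|1-u/u_j|_v,
\]
where the $u_j$ are the non-zero roots of $\psi$ in that disc.

The series $e_C$ has a positive $v$-adic radius of convergence. So for a small fixed $r$ in the value group, $\eps\mapsto u_0/(1+u_0e_C(\eps))$ maps the disc $|\eps|_v\le r$ isomorphically onto the disc $\mathcal B$ of radius $r\rho^2$ about $u_0$. This disc contains a point at distance at least $r\rho^2$ from every $u_j$. Therefore $-\log\max_{\mathcal B}|\psi|_v\asymp L^\kappa$. As before, the maximum equals $|D_n\psi(u_0)|_v\,r^n$, where $n\le n_0$ is the number of zeros of $\psi$ on $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
Since $h\in-u(1+uA[\![u]\!])$, we have $h(u_0)\ne0$. Let $x$ be the vector of values of \eqref{eq:gens} at $u_0$. Lemmas~\ref{L:taylor} and \ref{L:valuev}, together with \eqref{eq:liou}, give polynomials $P_L$ over $\F_q$ of degree $O(L\log^3L)$ with $-\log|P_L(x)|_v\asymp L^\kappa$. We conclude by Lemma~\ref{L:crit}, as in Section~\ref{S:main}.
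\end{proof}

\end{document}
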